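\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator*{\Ex}{\mathbf{E}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\spn}{span}
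\allowdisplaybreaks

\title{Time-Space Tradeoffs for Simon's Problem and Applications to Security of the Even--Mansour Cipher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Simon's algorithm finds the period of a two-to-one function on $\F_2^n$ with $O(n)$ quantum queries, and it stores $\Theta(n^2)$ bits in order to solve a linear system. We show that this much memory is essentially necessary.

Our main result is that every quantum algorithm for Simon's problem with $T$ queries and $S$ bits and qubits of memory in total satisfies
\[
S=\Omega\!\left(\frac{n^2}{\log^2(2+T/n)}\right).
\]
Thus $O(n)$ queries require $\Omega(n^2)$ memory, which is tight. Polynomially many queries require $\Omega(n^2/\log^2 n)$ memory, and memory $n^{2-\delta}$ requires $2^{\Omega(n^{\delta/2})}$ queries. The bound holds for the decision version, with the standard oracle and arbitrary quantum channels between queries. Known lower bounds for parity learning cover algorithms that use the oracle only to draw Fourier samples. For general algorithms, to our knowledge, no superlinear memory bound was known.

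As an application, the Even--Mansour cipher, which Simon's algorithm breaks, is secure against adversaries that have memory $o(n^2/\log^2 n)$ and make polynomially many forward queries in superposition.

The proof is a space-sensitive polynomial method. We show that the acceptance probability, as a function of the size of a random hidden subspace, is close to a polynomial of degree $O(\sqrt S)$, even when the number of queries is far larger than $\sqrt S$.
\end{abstract}

\section{Introduction}

How much memory does a quantum computer need in order to find a hidden period quickly?

In Simon's problem \cite{Sim97} we have oracle access to a function $f$ on $\F_2^n$. It is either one-to-one, or two-to-one with $f(x)=f(x+s)$ for a hidden $s\neq 0$. Simon's algorithm turns each query into a random vector orthogonal to $s$, and then runs Gaussian elimination. The quantum part needs only $2n$ qubits, or even $n+1$ with a hashed oracle \cite{MS22}. The elimination, however, needs $\Theta(n^2)$ bits. In contrast, period finding over the cyclic group $\mathbb{Z}_{2^n}$ takes $O(1)$ queries and $O(n)$ memory in total.

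The second stage of Simon's algorithm is by now well understood. Raz \cite{Raz16} proved that solving a stream of random linear equations over $\F_2$ takes $\Omega(n^2)$ bits or exponentially many equations. Garg, Kothari and Raz \cite{GKR20} proved the same for deciding whether a stream of vectors comes from a hidden subspace of dimension $\Omega(n)$. After partial progress by Liu, Raz and Zhan \cite{LRZ23}, Hamoudi, Magniez, Vidick and Wu \cite{HMVW26} extended Raz's theorem to quantum memory.

These theorems do not give a lower bound for Simon's problem itself. In a stream, every sample is independent of the past once the secret is fixed. A query algorithm faces the same function $f$ at every step. It can choose its superpositions, let them depend on values of $f$, repeat a computation, and undo a query long after making it.

Space lower bounds for general quantum query algorithms are scarce \cite{Aar21}. The established method, due to Borodin and Cook \cite{BC82}, needs a long output; see \cite{KSW07,HM23} for its quantum form. For short outputs, Hao, Huang and Liu \cite{HHL26} and Gao, Ji and Xie \cite{GJX26} proved tradeoffs for specially designed problems. For collision finding, Magniez and Zur \cite{MZ26} proved a tight tradeoff for label-symmetric algorithms, and Ding, Dong, Liu, Wu, Yang and Zhandry \cite{DDL26} proved $T^{5/2}S=\Omega(N)$ for all algorithms. In each of these results, a lack of memory costs a polynomial factor in queries. We show that for Simon's problem the cost is superpolynomial.

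\subsection{Our Results}

We study two problems.
\begin{enumerate}
\item \textbf{Simon's Problem}: The function $f:\F_2^n\to\F_2^n$ is either one-to-one, or there is an $s\ne0$ such that $f(x)=f(x')$ exactly when $x+x'\in\{0,s\}$. Decide which case holds, with error at most $1/3$.
\item \textbf{Random vs Periodic Function}: For a subspace $H\subseteq\F_2^n$, let $\cF_H$ be the uniform distribution on functions $f:\F_2^n\to\F_2^n$ that are constant on the cosets of $H$. Distinguish $\cF_{\{0\}}$ from $\cF_H$, where $H$ is a random subspace of a given dimension.
\end{enumerate}

The \emph{space} $S$ of an algorithm counts all the bits and qubits that it holds when it makes a query. Between queries it may apply any quantum channel. In particular, measurements, resets and computation are free.

\begin{theorem}[Simon's Problem]\label{thm:simon}
There is a constant $c>0$ such that every quantum algorithm that solves Simon's problem with space $S$ and $T$ queries satisfies
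\[
S>cn^2\qquad\text{or}\qquad T>n\cdot 2^{cn/\sqrt S}.
\]
In particular, $S=\Omega\big(n^2/\log^2(2+T/n)\big)$. The same holds for algorithms that are given a two-to-one instance and find $s$ with probability at least $2/3$.
\end{theorem}

\textbf{Upper bound}: Simon's algorithm has $T=O(n)$ and $S=O(n^2)$, and $\Omega(n)$ queries are necessary with any amount of space \cite{KNP07}. So Theorem~\ref{thm:simon} determines the space of query-optimal algorithms up to a constant factor. It determines the space of polynomial-query algorithms up to a factor $O(\log^2 n)$. At the other end, with $S=O(n)$ it gives $T=2^{\Omega(\sqrt n)}$, while a Grover search for $s$ makes $O(2^{n/2})$ queries. We do not determine whether space $o(n^2)$ forces $2^{\Omega(n)}$ queries.

\medskip
Theorem~\ref{thm:simon} follows from an average-case bound, which allows large hidden subspaces as well.

\begin{theorem}[Random vs Periodic Function]\label{thm:dist}
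There is a constant $c>0$ such that the following holds. Let $\cA$ be a quantum algorithm with space $S\le cn^2$ and $T\le n\cdot2^{cn/\sqrt S}$ queries. Let $V\subseteq \F_2^n$ be a subspace of dimension at least $n-1$, and let $H$ be a uniformly random subspace of $V$ of dimension $h\le n/2$. Then
\[
\Big|\Pr_{H,\ f\sim\cF_H}[\cA^f\text{ accepts}]-\Pr_{f\sim\cF_{\{0\}}}[\cA^f\text{ accepts}]\Big|\le 2^{-\sqrt S}.
\]
\end{theorem}

By averaging, the same bound holds if $\cA$ also has free access to an arbitrarily long read-only random string.

\subsection{Applications to Security of the Even--Mansour Cipher}

The Even--Mansour cipher \cite{EM97} encrypts $x$ as $E(x)=\pi(x+k_1)+k_2$. Here $\pi$ is a public random permutation of $\F_2^n$, and $k_1,k_2$ are independent uniform keys. The cipher resists quantum adversaries whose queries to $E$ are classical \cite{ABKM22}. If $E$ can be queried in superposition, Simon's algorithm recovers the key with $O(n)$ forward queries to $E$ and $\pi$ \cite{KM12,KLLN16}. That attack uses quadratic memory. We show that every efficient attack with the same access needs nearly as much.

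\begin{corollary}\label{cor:em}
There is a constant $c>0$ such that the following holds. An adversary with space $S\le cn^2$ that makes at most $n\cdot 2^{cn/\sqrt S}$ forward queries in superposition distinguishes $(\pi,E)$ from a pair of independent random permutations with advantage $O(2^{-\sqrt S})$.
\end{corollary}

The corollary does not cover queries to $\pi^{-1}$ or $E^{-1}$.

\section{Preliminaries}

Logarithms are to base $2$, and $[n]=\{1,\dots,n\}$. For $a,x\in\F_2^n$ let $\chi_a(x)=(-1)^{a\cdot x}$. We write $\Gr(V,h)$ for the set of $h$-dimensional subspaces of $V$, and $\one_U$ for the indicator function of a set $U$. An expectation over a finite set refers to the uniform distribution. The trace norm of a matrix $X$ is $\|X\|_{\rm tr}$. For a polynomial $P$, we write $\|P\|_1$ for the sum of the absolute values of its coefficients.

\subsubsection*{Space-Bounded Query Algorithms}

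\begin{definition}
An algorithm with space $S\ge 2n$ and $T$ queries acts on $S$ qubits. It starts in a fixed state. It then alternates $T$ applications of
\[
O_f|x,z,r\rangle=|x,z+f(x),r\rangle
\]
with arbitrary quantum channels that do not depend on $f$. It ends with a measurement.
\end{definition}

Hadamard gates on $z$ turn $O_f$ into the diagonal matrix with entries $(-1)^{z\cdot f(x)}$. A channel is an isometry followed by a partial trace, so it does not increase the trace norm of any matrix.

\begin{thmx}[\cite{Zha15}]\label{thm:switch}
A quantum algorithm with $T$ queries and unbounded space distinguishes a uniformly random function $\F_2^n\to\F_2^n$ from a uniformly random permutation with advantage $O(T^3/2^n)$.
\end{thmx}

\subsubsection*{Differences and the Lattice of Subspaces}

For a sequence $Q(0),Q(1),\dots$ define
\begin{equation}\label{eq:delta}
\Delta_0Q=Q,\qquad \Delta_{i+1}Q(h)=\Delta_iQ(h+1)-2^i\Delta_iQ(h).
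\end{equation}
The operator $\Delta_k$ annihilates every polynomial in $2^h$ of degree less than $k$.

For a subspace $U\subseteq\F_2^k$ of codimension $e$, let $\mu(U)=(-1)^e2^{\binom e2}$. We use two standard facts \cite[Section 3.10]{Sta12}. The first is M\"obius inversion: if $I(U)=\sum_{U'\subseteq U}J(U')$ for every subspace $U$, then $J(\F_2^k)=\sum_U\mu(U)I(U)$. The second is the identity $\sum_U\mu(U)z^{\dim U}=\prod_{i=0}^{k-1}(z-2^i)$, which gives
\begin{equation}\label{eq:mobius}
\Delta_kQ(h)=\sum_{U\subseteq\F_2^k}\mu(U)\,Q(h+\dim U).
\end{equation}

\subsubsection*{Polynomials}

Bernstein's inequality \cite{Zyg02} says that a complex trigonometric polynomial $u$ of degree at most $B$ satisfies $\sup|u'|\le B\sup|u|$. We also need that interpolation at powers of two is stable.

\begin{lemma}\label{lem:lagrange}
If $\deg P<m$ and $|P(2^h)|\le 1$ for $h=0,\dots,m-1$, then $\|P\|_1\le 60$.
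\end{lemma}

\begin{proof}
The Lagrange basis polynomial of the node $2^h$ has norm at most $\prod_{i\ne h}(1+2^i)/|2^h-2^i|$. The factors with $i>h$ multiply to at most $\prod_{e\ge1}\frac{1+2^{-e}}{1-2^{-e}}<9$. A factor with $i<h$ is at most $2^{2-(h-i)}$. Hence $\|P\|_1\le 9\sum_{h\ge0}2^{2h-h(h+1)/2}<60$.
\end{proof}

\section{Overview of the Proofs}

Section~\ref{sec:reduction} derives Theorem~\ref{thm:simon} and Corollary~\ref{cor:em} from Theorem~\ref{thm:dist}. Section~\ref{sec:main} proves Theorem~\ref{thm:dist}.

Let $Q(h)$ be the acceptance probability when the hidden subspace is random of dimension $h$, and put $y=2^h$. Koiran, Nesme and Portier \cite{KNP07} showed that $Q$ is a polynomial in $y$ of degree at most $2T$. This gives nothing once $T\gg n$. We fix $j\approx\sqrt S$ and prove instead that
\begin{equation}\label{eq:informal}
Q(h)=(\text{a polynomial in $y$ of degree}<j)+O\big((y/Y)^j\big)\qquad\text{for } y\le Y,
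\end{equation}
where $Y$ is exponentially large. Since $Q$ is bounded, it is then almost constant for $y\ll Y$.

The proof of \eqref{eq:informal} is an induction in which the number of queries doubles and $Y$ shrinks by a factor $2^{O(j)}$. We can afford about $n/\sqrt S$ doublings. In each one we bound $\Delta_kQ$ for $k=O(j)$, in three steps. The first difference $\Delta_1Q$ is a hybrid between consecutive dimensions, as used in \cite{GKR20} to relate distinguishing to learning. We need the higher differences in order to pay for the memory.

\paragraph{Differences become derivatives.}
We generate $f$ by rounding a Gaussian field that is constant on the cosets of $H$. Adding a period $s$ changes the covariance of the field. To first order, the effect is a second derivative in the direction of a random character $\chi_a$ with $a\perp H$, weighted by $\chi_a(s)$. A version of the Brydges--Kennedy--Abdesselam--Rivasseau forest formula \cite{BK87,AR95} expresses $\Delta_kQ$ exactly through $k$ such second derivatives, one for each of $k$ new periods $s_1,\dots,s_k$. By the product rule, each character $a_i$ enters the computation at only two places.

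\paragraph{Cutting the computation.}
We cut the computation into at most $15$ blocks by summing over the matrix entries of the memory at each cut. This costs a factor $2^{O(S)}$. As in \cite{BC82,KSW07}, we pay for it with a quantity that is exponentially small in $S$. (Differences, the product rule and a high moment are combined to a similar end in \cite{DDL26}.) By pigeonhole, two disjoint short parts of the computation each contain both places of $j$ of the characters. We bound the rest of the computation by $1$. This is done for every fixed value of the field, so it does not matter that all the blocks query the same oracle.

\paragraph{Finding periods implies distinguishing.}
After the inequality $|\Xi_1\Xi_2|\le(|\Xi_1|^2+|\Xi_2|^2)/2$, we are left with a quantity $R(h)$ that involves half as many queries. Informally, it measures whether a short computation can locate the cosets $s_i+H$ for $j$ indices $i$. All representatives of these cosets play the same role, so $R(h)=y^jR'(h)$, where $R'$ refers to one choice of representatives. The induction hypothesis applies to both $R$ and $R'$. A polynomial of degree less than $j$ that is divisible by $y^j$ is zero, and a robust form of this fact gives $R(h)\le 2^{O(j^2)}(y/Y)^j$.

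Altogether $|\Delta_kQ(h)|\le 2^{O(S+j^2)}(y/Y)^j$. Dividing $Y$ by $2^{O(S/j+j)}=2^{O(j)}$ absorbs the prefactor and restores \eqref{eq:informal}.

\section{Time-Space Tradeoffs through Reduction to Random Functions}\label{sec:reduction}

In this section we assume Theorem~\ref{thm:dist}. Note that $2n\le S\le cn^2$ forces $n\ge 2/c$, so $n$ is large when $c$ is small. Moreover, for small $c$, the bounds $S\le cn^2$ and $T\le n2^{cn/\sqrt S}$ give $T^3/2^n\le 2^{-\sqrt S}$.

\subsection{Proof of Theorem~\ref{thm:simon}}

Suppose that $\cA$ solves Simon's problem with $S\le cn^2$ and $T\le n2^{cn/\sqrt S}$. Fix $H$ of dimension $0$ or $1$, and let $r_H$ map each point to a fixed representative of its coset. If $\psi$ is a random function, then $\psi\circ r_H$ has distribution $\cF_H$. If $\psi$ is a permutation, then $\psi\circ r_H$ is an instance of Simon's problem, and it is one-to-one exactly when $H=\{0\}$.

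A query to $\psi\circ r_H$ costs one query to $\psi$. By Theorem~\ref{thm:switch}, $\cA$ therefore distinguishes $\cF_{\{0\}}$ from $\cF_H$, for a random $H$ of dimension $1$, with advantage at least $1/3-O(2^{-\sqrt S})$. For small $c$ this contradicts Theorem~\ref{thm:dist}.

If $T>n2^{cn/\sqrt S}$, then $S>c^2n^2/\log^2(T/n)$. This gives the second assertion. Finally, an algorithm that finds $s$ also solves the decision problem, by checking that its output satisfies $s\ne0$ and $f(s)=f(0)$. The check takes two more queries and $O(n)$ more qubits, which affects only the constant $c$. \qed

\subsection{Proof of Corollary~\ref{cor:em}}

View the two oracles as one function $f$ on $\F_2\times\F_2^n$, with $f(0,x)=\pi(x)$ and $f(1,x)=E(x)$. Fix $k_2$. An algorithm can add $k_2$ to the answers of the second oracle by itself, and doing so preserves the distribution of two independent permutations. So we may assume $k_2=0$.

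By Theorem~\ref{thm:switch}, we may replace every random permutation by a random function at a cost of $O(2^{-\sqrt S})$. Then $f$ is either uniformly random, or uniformly random subject to having the period $(1,k_1)$. An oracle with $n+1$ output bits simulates one with $n$ output bits, if the extra answer qubit is kept in the state $|+\rangle$. After decreasing $c$, we can thus apply Theorem~\ref{thm:dist} in dimension $n+1$.

Let $p_s$ be the acceptance probability under $\cF_{\{0,s\}}$. We apply the theorem with $h=1$, once with $V=\F_2^{n+1}$ and once with $V=\{0\}\times\F_2^n$. Both times it gives $|\sum_{s\in V}(p_s-p_0)|\le |V|\,2^{-\sqrt S}$. Subtracting the two sums, we get $|\Ex_{k_1}p_{(1,k_1)}-p_0|\le 3\cdot2^{-\sqrt S}$. \qed

\section{Time-Space Tradeoff for Random Periodic Functions}\label{sec:main}

We first define a class of computations and a class of input distributions that are wide enough for the induction.

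\subsection{Formal Setup}

Fix a positive integer $j$ divisible by $8$ and a dimension $d\le 2^{j^2}$. Put
\[
B=2^{6j},\qquad k=240j,\qquad g=61000j,\qquad w=62000j .
\]
We have not tried to optimize these constants.

\subsubsection*{Programs}

A \emph{field} $\phi$ assigns a vector $\phi(x)=(\phi_1(x),\dots,\phi_n(x))\in\R^n$ to each $x\in\F_2^n$.

\begin{definition}
A \emph{fixed step} is a linear map on $d\times d$ complex matrices that does not depend on $\phi$ and does not increase the trace norm.

A \emph{query step} is a map $X\mapsto U(\phi)X$ or $X\mapsto XU(\phi)$, where $U(\phi)$ is diagonal with entries $u_\omega(\phi(x_\omega))$, $\omega\in[d]$. Here $x_\omega\in\F_2^n$, and $u_\omega:\R^n\to\C$ is a trigonometric polynomial of degree at most $B$ in each variable with $|u_\omega|\le1$.

A \emph{program} is a function $F(\phi)=\Lambda(A_m\cdots A_1X_0)$. Here $A_1,\dots,A_m$ are steps, $\|X_0\|_{\rm tr}\le1$, and $\Lambda$ is a linear functional with $|\Lambda(X)|\le\|X\|_{\rm tr}$. The \emph{length} of the program is its number of query steps.
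\end{definition}

For $a\in\F_2^n$ and $\nu\in[n]$, let $\partial_{a,\nu}=\sum_x\chi_a(x)\,\partial/\partial\phi_\nu(x)$. Programs have the following properties.

\begin{description}
\item[(P1) Boundedness.] We have $|F(\phi)|\le1$, since no step increases the trace norm.

\item[(P2) Products.] The functions $-F$ and $\overline F$ are programs of the same length as $F$. A product $FF'$ of programs is a program whose length is the sum of the two lengths. To see this, join the two programs by the fixed step $X\mapsto\Lambda(X)X_0'$.

\item[(P3) Cuts.] Suppose that $m$ cuts divide the sequence of steps into $m+1$ blocks. Then $F$ is a sum of $d^{2m}$ terms. Each term is a product of $m+1$ programs, one for each block, made of the steps of that block. To see this, insert the identity $X=\sum_{\omega,\omega'}X_{\omega\omega'}|\omega\rangle\langle\omega'|$ at each cut, and note that $|X_{\omega\omega'}|\le\|X\|_{\rm tr}$.

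\item[(P4) Derivatives.] For a query step, $\partial_{a,\nu}U(\phi)=B\cdot Z_aU'(\phi)$. Here $Z_a$ is diagonal with entries $\chi_a(x_\omega)$, and $U'$ is obtained from $U$ by replacing each $u_\omega$ with $B^{-1}$ times its $\nu$-th partial derivative. Multiplication by $Z_a$ is a fixed step. By Bernstein's inequality, multiplication by $U'$ is a query step, and it does not depend on $a$.
\end{description}

\subsubsection*{Gaussian Averages}

Let $F(\phi)=\sum_\xi\widehat F(\xi)\exp\big(\mathrm{i}\sum_{x,\nu}\xi_\nu(x)\phi_\nu(x)\big)$ be a trigonometric polynomial, for example a program. For $b:\F_2^n\to\R$ define
\begin{equation}\label{eq:avg}
\av{F}_b=\sum_\xi\widehat F(\xi)\exp\Big(-\frac12\sum_{\nu,x,x'}b(x+x')\,\xi_\nu(x)\xi_\nu(x')\Big).
\end{equation}
The \emph{covariance} of a probability distribution $\beta$ on $\F_2^n$ is the function $b(x)=\Ex_{a\sim\beta}\chi_a(x)$. For such $b$, the number $\av F_b$ is the expectation of $F(\phi)$, where $\phi_1,\dots,\phi_n$ are independent centered Gaussian vectors with $\Ex[\phi_\nu(x)\phi_\nu(x')]=b(x+x')$.

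If $\gamma=\sum_a\alpha(a)\chi_a$ with real coefficients $\alpha(a)$, then differentiating \eqref{eq:avg} gives
\begin{equation}\label{eq:heat}
\frac{d}{d\lambda}\av F_{b+\lambda\gamma}=\Big\langle\frac12\sum_{\nu\in[n]}\sum_a\alpha(a)\,\partial_{a,\nu}^2F\Big\rangle_{b+\lambda\gamma}.
\end{equation}

\subsubsection*{Backgrounds and Profiles}

During the induction, some periods of the field become known. The next definition keeps them apart from the space in which the unknown periods lie.

\begin{definition}
A \emph{background} is a pair $(V,\beta)$. Here $V\subseteq\F_2^n$ is a subspace, and $\beta$ is a probability distribution on $\F_2^n$ whose covariance $b$ vanishes outside some subspace $K$ with $K\cap V=\{0\}$.
\end{definition}

If $(V,\beta)$ is a background, then so is $(V',\beta)$ for every subspace $V'\subseteq V$. Since $b$ vanishes on $V\setminus\{0\}$, the restriction of $\chi_a$ to $V$ is a uniformly random character of $V$ when $a\sim\beta$. For a subspace $H\subseteq V$, let
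\begin{equation}\label{eq:betaH}
\beta_H(a)=\beta(a)\sum_{\eta\in H}\chi_a(\eta)=|H|\,\one_{H^\perp}(a)\,\beta(a).
\end{equation}
This is a probability distribution, and its covariance is $b_H(x)=\sum_{\eta\in H}b(x+\eta)$. The \emph{profile} of a program $F$ over $(V,\beta)$ is
\[
Q(h)=\Ex_{H\in\Gr(V,h)}\av F_{b_H},\qquad 0\le h\le\dim V .
\]
By (P1), $|Q(h)|\le1$.

\begin{definition}
Let $Q$ be a complex sequence defined at least on $\{0,\dots,M\}$. Let $\|Q\|_{(M)}$ be the minimum of $\|P\|_1+\varepsilon$ over all polynomials $P$ of degree less than $j$ and all $\varepsilon\ge0$ such that
\[
|Q(h)-P(z)|\le\varepsilon z^j\qquad\text{for } h=0,\dots,M,\text{ where } z=2^{h-M}.
\]
\end{definition}

This quantity is homogeneous and satisfies the triangle inequality. Multiplying $Q$ by $z$ does not increase it: the term of degree $j$ in $zP(z)$ can be moved into the error, and $z\le 1$. Hence, for every polynomial $p$,
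\begin{equation}\label{eq:mult}
\|p(z)\,Q\|_{(M)}\le\|p\|_1\,\|Q\|_{(M)}.
\end{equation}

\subsection{Main Result}

\begin{theorem}\label{thm:main}
Let $q\ge0$ and $M\ge2j$ be integers, let $\ell=2^qj$, and assume $n\ell\le2^j$. Let $(V,\beta)$ be a background with $\dim V\ge M+(q+1)w$. Then the profile $Q$ over $(V,\beta)$ of any program of length at most $\ell$ satisfies $\|Q\|_{(M)}\le121$.
\end{theorem}

We prove this in Section~\ref{sec:proof}. First we show that it implies Theorem~\ref{thm:dist}. The link is the following lemma, whose proof is a hybrid argument in the style of \cite{BBBV97}.

\begin{lemma}\label{lem:round}
Let $\cA$ have space $S$ and $T$ queries, and let $d=2^S$. There is a program $F$ of length $2T$ such that, for every subspace $H$,
\[
\Big|\av F_{\one_H}-\Pr_{f\sim\cF_H}[\cA^f\text{ accepts}]\Big|\le\frac{5nT}{\sqrt B}.
\]
\end{lemma}

\begin{proof}
Let $\sigma(\theta)$ be the sign of $\sin\theta$, and let $\sigma_B$ be its Fej\'er mean of degree $B$. Then $\sigma_B$ is real and odd, and $|\sigma_B|\le1$. The $m$-th Fourier coefficient of $\sigma$ has absolute value at most $2/(\pi|m|)$. So the mean of $(\sigma-\sigma_B)^2$ over a period is at most
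\[
\frac{8}{\pi^2}\sum_{m\ge1}\min\{m^{-2},(B+1)^{-2}\}\le\frac2B.
\]
A standard Gaussian $\theta$, taken modulo $2\pi$, has density at most $1+2\sum_{m\ge1}e^{-m^2/2}<3$ relative to the uniform distribution. Hence $\Ex(\sigma(\theta)-\sigma_B(\theta))^2\le6/B$.

Let $\phi$ be the Gaussian field with covariance $\one_H$. It is constant on cosets of $H$, and its values for different cosets or different $\nu$ are independent standard Gaussians. Define $f$ by $(-1)^{f(x)_\nu}=\sigma(\phi_\nu(x))$. Then $f\sim\cF_H$. Let $e(x)=\sum_\nu|\sigma-\sigma_B|(\phi_\nu(x))$, so that $\Ex e(x)^2\le6n^2/B$. Since $\sigma$ is odd and $|\sigma-\sigma_B|$ is even, $e(x)$ is independent of $f$.

Write the oracle in diagonal form $O$, with entry $(-1)^{z\cdot f(x)}$ at the basis state $\omega=(x,z,r)$. Let $U(\phi)$ be diagonal with entry $\prod_{\nu:z_\nu=1}\sigma_B(\phi_\nu(x))$. The two entries differ by at most $e(x)$. Let $F$ be the acceptance probability of $\cA$ with every map $X\mapsto OXO$ replaced by the two query steps that make up $X\mapsto UXU$.

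Make these replacements one at a time, from the last query to the first. Let $\rho$ be the state of $\cA^f$ just before the query being replaced. It depends only on $f$. The later steps do not increase the trace norm, so the value changes by at most
\[
\|U\rho U-O\rho O\|_{\rm tr}\le2\|(U-O)\rho\|_{\rm tr}\le2\Big(\sum_{\omega=(x,z,r)}\rho_{\omega\omega}\,e(x)^2\Big)^{1/2}.
\]
By independence and Jensen's inequality, the expectation of this bound is at most $2n\sqrt{6/B}\le5n/\sqrt B$. Summing over the $T$ queries proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
Let $j$ be the least multiple of $8$ with $j\ge\sqrt S$, let $d=2^S$, and let $\kappa=n/\sqrt S$. Since $2n\le S\le cn^2$, the numbers $n$, $j$ and $\kappa$ are as large as we wish when $c$ is small. Also $j\le2\sqrt S$, $n\le j^2$ and $\kappa\le j$.

Let $q\ge0$ be the least integer with $\ell=2^qj\ge2T$. Then $2^q\le4\kappa2^{c\kappa}$. For small $c$ we get
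\[
n\ell\le4j^42^{cj}\le2^j\qquad\text{and}\qquad(q+1)w\le(3+\log\kappa+c\kappa)\cdot124000\sqrt S\le n/5 .
\]
Take $M=\lceil3n/4\rceil$. Then $M\ge2j$ and $\dim V\ge M+(q+1)w$. Let $\beta$ be uniform on $\F_2^n$. Then $(V,\beta)$ is a background with $K=\{0\}$, and $b_H=\one_H$.

By Theorem~\ref{thm:main}, the profile $Q$ of the program from Lemma~\ref{lem:round} satisfies $\|Q\|_{(M)}\le121$. If $P$ is the polynomial that attains this norm, then $|Q(h)-P(0)|\le121\cdot2^{h-M}$ for all $h\le M$. So $|Q(h)-Q(0)|\le242\cdot2^{-n/4}$ for $h\le n/2$. The advantage of $\cA$ is therefore at most
\[
242\cdot2^{-n/4}+\frac{10nT}{\sqrt B}\le242\cdot2^{-n/4}+5\cdot2^{-2j}\le2^{-\sqrt S}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We use four lemmas, which are proved in Section~\ref{sec:lemmas}. The first turns a bound on $\Delta_kQ$ into a bound on the norm of $Q$.

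\begin{lemma}\label{lem:diff}
Let $M\ge0$ and $M'=M+g+j\le2^{j-1}$. Let $Q$ be defined on $\{0,\dots,M'+k\}$, with $|Q|\le1$ and
\begin{equation}\label{eq:goal}
|\Delta_kQ(h)|\le2^{gj}\cdot2^{j(h-M')}\qquad\text{for }h=0,\dots,M'.
\end{equation}
Then $\|Q\|_{(M)}\le121$.
\end{lemma}

The second is the forest formula of \cite{BK87,AR95}, with linear independence in place of acyclicity. Let $\Sigma_m=\{t\in\R^m:1\ge t_1\ge\dots\ge t_m\ge0\}$. For a linearly independent tuple $\bu=(u_1,\dots,u_m)$ in $\F_2^k$ and $t\in\Sigma_m$, put $t_0=1$, $t_{m+1}=0$ and
\[
\lambda(\bu,t)=\sum_{i=0}^m(t_i-t_{i+1})\,\one_{\spn(u_1,\dots,u_i)}\ \in\ \R^{\F_2^k}.
\]

\begin{lemma}\label{lem:forest}
Let $\Psi$ be a smooth function of real variables $(\lambda_u)_{u\in\F_2^k}$, and let $\Psi_{\bu}$ denote its mixed partial derivative in $\lambda_{u_1},\dots,\lambda_{u_m}$. Then
\[
\sum_{U\subseteq\F_2^k}\mu(U)\,\Psi(\one_U)=\sum_{\bu}\int_{\Sigma_k}\Psi_\bu(\lambda(\bu,t))\,dt,
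\]
where $U$ ranges over the subspaces and $\bu$ over the ordered bases of $\F_2^k$.
\end{lemma}

The third lets a program depend on a few random vectors orthogonal to the hidden subspace.

\begin{lemma}\label{lem:samples}
Let $(V,\beta)$ and $(V,\beta')$ be backgrounds with $\dim V\ge M+2k$, and let $b'$ be the covariance of $\beta'$. Let $m\le k$, and let $F_a$ be a program for each $a\in(\F_2^n)^m$. Suppose that for every $a$ and every subspace $V''\subseteq V$ of codimension at most $k$, the profile of $F_a$ over $(V'',\beta')$ has $\|\cdot\|_{(M)}$ at most $121$. Then the sequence
\[
R(h)=\Ex_{H\in\Gr(V,h)}\ \Ex_{a\sim\beta_H^m}\av{F_a}_{b'_H}
\]
satisfies $\|R\|_{(M)}\le242$.
\end{lemma}

The fourth is the robust divisibility argument from the overview.

\begin{lemma}\label{lem:vanish}
Let $M\ge2j$. Suppose that $\|R\|_{(M)}\le 242$, $\|R'\|_{(M)}\le242$, and $R(h)=2^{jh}R'(h)$ for $h=0,\dots,M$. Then $|R(h)|\le2^{5j^2}\cdot2^{j(h-M)}$ for $h=0,\dots,M$.
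\end{lemma}

We now prove Theorem~\ref{thm:main} by induction on $q$, for all $M$, all backgrounds and all programs at once. Fix $M$, $(V,\beta)$ and a program $F$ of length at most $\ell$, and put $M'=M+g+j$. Since $w\ge g+j+2k$,
\begin{equation}\label{eq:room}
\dim V-2k\ge M'+qw .
\end{equation}
Also $M'\le n\le2^{j-1}$. By Lemma~\ref{lem:diff}, it suffices to prove \eqref{eq:goal} for the profile $Q$ of $F$.

\paragraph{The base case.}
Let $q=0$, so that $F$ has length at most $j$. Expanding the matrix products shows that every frequency $\xi$ of $F$ is supported on at most $j$ points of $\F_2^n$. Fix $\xi$, let $N$ be the span of these points, and let $W=V\cap(N+K)$. Since $V\cap K=\{0\}$, we have $\dim W\le j$.

For $x\in N$, a term $b(x+\eta)$ of $b_H(x)$ can be nonzero only if $\eta\in W$. So the term of $\xi$ in $\av F_{b_H}$ depends only on $H\cap W$. It is therefore a linear combination of the indicators of the events $W'\subseteq H$, over the subspaces $W'\subseteq W$. For uniform $H\in\Gr(V,h)$,
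\[
\Pr[W'\subseteq H]=\prod_{i=0}^{\dim W'-1}\frac{2^h-2^i}{|V|-2^i}.
\]
Thus $Q$ is a polynomial in $2^h$ of degree at most $j<k$, and $\Delta_kQ=0$.

\medskip
From now on $q\ge1$ and $0\le h\le M'$.

\paragraph{Step 1: Differences become derivatives.}
Let $\cD_h$ be the uniform distribution on pairs $(H,s)$, where $H\in\Gr(V,h)$ and $s=(s_1,\dots,s_k)\in V^k$ is linearly independent modulo $H$. We also view $s$ as the linear map $\F_2^k\to V$ that sends the $i$-th unit vector to $s_i$. For each subspace $U\subseteq\F_2^k$, the space $H+s(U)$ is uniform in $\Gr(V,h+\dim U)$. By \eqref{eq:mobius},
\[
\Delta_kQ(h)=\Ex_{(H,s)\sim\cD_h}\ \sum_U\mu(U)\av F_{b_{H+s(U)}}.
\]

Fix $(H,s)$. For $u\in\F_2^k$ let
\[
\gamma_u(x)=b_H(x+s(u))=\Ex_{a\sim\beta_H}\chi_a(s(u))\,\chi_a(x).
\]
Then $b_{H+s(U)}=\sum_{u\in U}\gamma_u$. We apply Lemma~\ref{lem:forest} to $\Psi(\lambda)=\av F_{\sum_u\lambda_u\gamma_u}$, and we compute the derivatives of $\Psi$ by \eqref{eq:heat}. For every ordered basis $\bu$, the pair $(H,(s(u_1),\dots,s(u_k)))$ again has distribution $\cD_h$. So all bases contribute equally after averaging, and we get
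\begin{equation}\label{eq:step1}
\Delta_kQ(h)=\frac{|\GL_k(\F_2)|}{2^k}\int_{\Sigma_k}\ \sum_{\nu\in[n]^k}\ \Ex_{(H,s)\sim\cD_h}\ \Ex_{a\sim\beta_H^k}\Big\langle\prod_{i=1}^k\chi_{a_i}(s_i)\cdot\prod_{i=1}^k\partial_{a_i,\nu_i}^2F\Big\rangle_{b^{s,t}_H}dt,
\end{equation}
where
\begin{equation}\label{eq:bst}
b^{s,t}_H=\sum_{i=0}^k(t_i-t_{i+1})\,b_{H+\spn(s_1,\dots,s_i)}.
\end{equation}
The function $b^{s,t}_H$ is a convex combination of covariances. Hence $\av{\cdot}_{b^{s,t}_H}$ is an expectation over a Gaussian field, and pointwise inequalities may be used inside it.

\paragraph{Step 2: Cutting the computation.}
Fix $t$ and $\nu$, and expand the $2k$ derivatives in \eqref{eq:step1} by the product rule. Each derivative falls on one query step, so there are at most $\ell^{2k}$ terms. By (P4), each term equals $B^{2k}F_a$ for a program $F_a$ of length at most $\ell$. This program depends on $a$ only through $2k$ inserted fixed steps, which we call \emph{marks}. For each $i\in[k]$, two of the marks belong to $i$, and they depend only on $a_i$. Derivatives that fall on the same query step give separate marks. The positions of the marks depend only on the term, and not on $a$, $H$, $s$ or $h$.

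Fix a term. For $m=1,\dots,7$, cut the sequence of steps after query step number $m\ell/8$, if it exists, and after mark number $mk/4$. These at most $14$ cuts give at most $15$ blocks. Each block has at most $\ell/8$ query steps and at most $k/4$ marks.

The \emph{type} of $i\in[k]$ is the set of one or two blocks that contain its marks. There are at most $15+\binom{15}2=120$ types. Since $k=240j$, some set $J_1$ of $j$ indices has a common type $\mathcal T_1$. The blocks of $\mathcal T_1$ contain at most $k/2$ marks, so at least $k/2=120j$ indices have no mark in them. Among those, some set $J_2$ of $j$ indices has a common type $\mathcal T_2$, which is disjoint from $\mathcal T_1$. Let $J_0=[k]\setminus(J_1\cup J_2)$, and write $a^{(r)}=(a_i)_{i\in J_r}$ for $r=0,1,2$.

By (P3) and (P2), $F_a$ is a sum of at most $d^{28}$ products of the form
\[
L_0(a^{(0)})\cdot L_1(a^{(1)},a^{(0)})\cdot L_2(a^{(2)},a^{(0)}).
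\]
For $r=1,2$, the program $L_r$ collects the blocks of $\mathcal T_r$ and has length at most $\ell/4$. The program $L_0$ collects the other blocks. Fix one product. For $r=1,2$ define the function of $\phi$
\[
\Xi_r=\Ex_{a^{(r)}\sim\beta_H^{j}}\Big[\prod_{i\in J_r}\chi_{a_i}(s_i)\cdot L_r(a^{(r)},a^{(0)})\Big].
\]
Given $H$, the vectors $a_i$ are independent, and $|L_0|\le1$ by (P1). So for all $H$, $s$, $a^{(0)}$ and $\phi$,
\begin{equation}\label{eq:amgm}
\Big|\Ex_{a^{(1)},\,a^{(2)}}\prod_{i=1}^k\chi_{a_i}(s_i)\cdot L_0L_1L_2\Big|\le|\Xi_1|\,|\Xi_2|\le\frac{|\Xi_1|^2+|\Xi_2|^2}{2}.
\end{equation}

\paragraph{Step 3: Applying the induction hypothesis.}

\begin{claim}\label{claim:R}
For $r=1,2$ and $0\le h\le M'$,
\[
R(h):=\Ex_{(H,s)\sim\cD_h}\ \Ex_{a^{(0)}\sim\beta_H^{k-2j}}\av{|\Xi_r|^2}_{b_H^{s,t}}\ \le\ 2^{5j^2}\cdot2^{j(h-M')}.
\]
\end{claim}

\begin{proof}
Let $\Theta(s)$ be defined like $\Xi_r$, but with $a^{(r)}$ drawn from $\beta^j$ instead of $\beta_H^j$. By \eqref{eq:betaH},
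\[
\Xi_r=\sum_{\eta\in H^{J_r}}\Theta(s+\eta),
\]
where $s+\eta$ is obtained by adding $\eta_i$ to $s_i$ for each $i\in J_r$. Given $H$, replacing $s$ by $s+\eta$ preserves the distribution of $s$. It does not change $b_H^{s,t}$, by \eqref{eq:bst}. It does not change $\Xi_r$ either, because $\beta_H$ is supported on $H^\perp$. Expanding the first factor of $|\Xi_r|^2=\Xi_r\overline{\Xi_r}$ therefore gives $|H|^j$ equal terms:
\begin{equation}\label{eq:RR}
R(h)=2^{jh}R'(h),\qquad\text{where}\qquad R'(h)=\Ex_{(H,s)\sim\cD_h}\ \Ex_{a^{(0)}\sim\beta_H^{k-2j}}\av{\Theta(s)\,\overline{\Xi_r}}_{b_H^{s,t}}.
\end{equation}

Next we bound the norms of $R$ and $R'$. We can sample $\cD_h$ in three stages. Choose a uniform linearly independent tuple $s\in V^k$, then a uniform complement $V'$ of $\spn(s)$ in $V$, and then a uniform $H\in\Gr(V',h)$. The resulting distribution of $(H,s)$ is invariant under $\GL(V)$, which acts transitively on the support of $\cD_h$, so it is $\cD_h$. The distribution of $(s,V')$ does not depend on $h$. Fix $(s,V')$ and let
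\[
\beta'=\sum_{i=0}^k(t_i-t_{i+1})\,\beta_{\spn(s_1,\dots,s_i)}.
\]
The covariance $b'$ of $\beta'$ vanishes outside $K+\spn(s)$, and this space meets $V'$ only in $0$. So both $(V',\beta)$ and $(V',\beta')$ are backgrounds. Moreover, $b'_H=b_H^{s,t}$ for every subspace $H\subseteq V'$.

Write out $|\Xi_r|^2$ using two independent copies $a^{(r)}$ and $\tilde a^{(r)}$. Conditioned on $(s,V')$, the sequence $R$ then has the form in Lemma~\ref{lem:samples}, over the space $V'$. The vectors drawn from $\beta_H$ are the $k$ vectors in $(a^{(0)},a^{(r)},\tilde a^{(r)})$, and the programs are
\[
\prod_{i\in J_r}\chi_{a_i}(s_i)\chi_{\tilde a_i}(s_i)\cdot L_r(a^{(r)},a^{(0)})\cdot\overline{L_r(\tilde a^{(r)},a^{(0)})}.
\]
By (P2), these have length at most $\ell/2=2^{q-1}j$. The sequence $R'$ has the same form, with $k-j$ vectors drawn from $\beta_H$, once we also fix $a^{(r)}\sim\beta^j$. The distribution of this $a^{(r)}$ does not depend on $H$ or $h$.

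By \eqref{eq:room}, every subspace of $V'$ of codimension at most $k$ has dimension at least $M'+qw$. So the induction hypothesis, for $q-1$ and $M'$, provides the assumption of Lemma~\ref{lem:samples} with $M'$ in place of $M$. Also $\dim V'\ge M'+w+k\ge M'+2k$. We apply the lemma and average over the choices that we fixed. This gives $\|R\|_{(M')}\le 242$ and $\|R'\|_{(M')}\le242$. The claim now follows from \eqref{eq:RR} and Lemma~\ref{lem:vanish}.
\end{proof}

It remains to collect the factors. In \eqref{eq:step1} we have $|\GL_k(\F_2)|\le2^{k^2}$, and $\Sigma_k$ has volume at most $1$. There are $n^k$ choices of $\nu$. For each of them there are at most $\ell^{2k}$ terms of weight $B^{2k}$, and each term splits into at most $d^{28}$ products. By \eqref{eq:amgm} and Claim~\ref{claim:R},
\[
|\Delta_kQ(h)|\le2^{k^2}(n\ell B)^{2k}d^{28}\cdot2^{5j^2}\cdot2^{j(h-M')}.
\]
Since $n\ell B\le2^{7j}$ and $d\le2^{j^2}$, the logarithm of the factor in front of $2^{j(h-M')}$ is at most
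\[
(57600+3360+28+5)\,j^2\le gj.
\]
This proves \eqref{eq:goal} and completes the induction. \qed

\subsection{Proofs of Lemmas~\ref{lem:diff}--\ref{lem:vanish}}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:diff}]
Put $\Gamma=2^{gj}$ and $\zeta(h)=2^{j(h-M')}$. For $i\le k$, let $e_i$ be the maximum of $|\Delta_iQ(h)|/\zeta(h)$ over $0\le h\le M'$. By assumption, $e_k\le\Gamma$.

We first show that $e_j\le\Gamma$. For $j\le i<k$ and $h<M'$, \eqref{eq:delta} gives
\[
\frac{|\Delta_iQ(h)|}{\zeta(h)}\le\frac{|\Delta_iQ(h+1)|+|\Delta_{i+1}Q(h)|}{2^i\zeta(h)}\le\frac{|\Delta_iQ(h+1)|}{\zeta(h+1)}+2^{-j}e_{i+1}.
\]
At the endpoint we have $\zeta(M')=1$ and $|\Delta_iQ(M')|\le\prod_{m=0}^{i-1}(1+2^m)\le2^{k^2}\le\Gamma/2$. Hence
\[
e_i\le\Gamma/2+M'2^{-j}e_{i+1}\le\Gamma/2+e_{i+1}/2 .
\]
Downward induction on $i$ gives $e_j\le\Gamma$.

Let $p$ be the polynomial of degree less than $j$ with $p(2^h)=Q(h)$ for $h=0,\dots,j-1$. Let $N(h)=Q(h)-p(2^h)$. Then $\Delta_jN=\Delta_jQ$, and $\Delta_iN(0)=0$ for $i<j$. We claim that $|\Delta_iN(h)|\le\Gamma\zeta(h)$ for all $i\le j$ and $h\le M'$. This holds for $i=j$. For $i<j$ it follows by downward induction on $i$ and upward induction on $h$, because
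\[
|\Delta_iN(h+1)|\le2^i|\Delta_iN(h)|+|\Delta_{i+1}N(h)|\le(2^i+1)\,\Gamma\zeta(h)\le\Gamma\zeta(h+1).
\]
Taking $i=0$, we get
\[
|Q(h)-p(2^h)|\le\Gamma\zeta(h)=2^{j(h-M-j)}\qquad\text{for }0\le h\le M'.
\]
Let $P(z)=p(2^Mz)$. The cases $h=M,\dots,M+j-1$ show that $|P|\le2$ at $z=1,2,\dots,2^{j-1}$. So $\|P\|_1\le120$ by Lemma~\ref{lem:lagrange}. For $h\le M$ and $z=2^{h-M}$ we have $|Q(h)-P(z)|\le z^j$. Thus $\|Q\|_{(M)}\le121$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:forest}]
Fix a subspace $U$. For $m\ge0$, with $\bu$ ranging over the linearly independent $m$-tuples in $U$, let
\begin{align*}
A_m&=\sum_\bu\int_{\Sigma_m}\Psi_\bu\big(\lambda(\bu,t)+t_m\one_{U\setminus\spn(\bu)}\big)\,dt,\\
C_m&=\sum_\bu\int_{\Sigma_m}\Psi_\bu\big(\lambda(\bu,t)\big)\,dt .
\end{align*}
For $m=0$ there is one tuple and no integral. Then $A_0=\Psi(\one_U)$, and $A_m=0$ for $m>\dim U$. By the fundamental theorem of calculus, the integrands of $A_m$ and $C_m$ differ by
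\[
\int_0^{t_m}\sum_{u\in U\setminus\spn(\bu)}\Psi_{(\bu,u)}\big(\lambda(\bu,t)+\tau\one_{U\setminus\spn(\bu)}\big)\,d\tau .
\]
The argument of $\Psi_{(\bu,u)}$ here equals $\lambda\big((\bu,u),(t,\tau)\big)+\tau\one_{U\setminus\spn(\bu,u)}$. Hence $A_m=C_m+A_{m+1}$, and so $\Psi(\one_U)=\sum_mC_m$.

Group the tuples by their span. This gives $\Psi(\one_U)=\sum_{U'\subseteq U}J(U')$, where $J(U')$ is the sum of $\int\Psi_\bu(\lambda(\bu,t))\,dt$ over the ordered bases $\bu$ of $U'$. The number $J(U')$ does not depend on $U$. M\"obius inversion now gives the stated formula for $J(\F_2^k)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:samples}]
Let $v=\dim V$, $Y=2^M$ and $y=2^h=Yz$, where $h\le M$. For $a=(a_1,\dots,a_m)$, let $V_a$ be the set of vectors of $V$ that are orthogonal to every $a_i$. Let $\rho=\rho(a)\le m$ be the codimension of $V_a$ in $V$, and let $Q_a$ be the profile of $F_a$ over $(V_a,\beta')$.

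By \eqref{eq:betaH}, $\beta_H^m(a)$ equals $y^m\beta^m(a)$ if $H\subseteq V_a$, and it is $0$ otherwise. Conditioned on $H\subseteq V_a$, the space $H$ is uniform in $\Gr(V_a,h)$. Therefore
\[
R(h)=\Ex_{a\sim\beta^m}\big[p_a(z)\,Q_a(h)\big],
\]
where
\[
p_a(z)=y^m\Pr_H[H\subseteq V_a]=y^m\prod_{i=0}^{\rho-1}\frac{2^{v-h}-2^i}{2^v-2^i}=(Yz)^{m-\rho}\prod_{i=0}^{\rho-1}\frac{1-2^{i-v}Yz}{1-2^{i-v}}.
\]
This is a polynomial in $z$. Put $\varepsilon=2^{k-v}Y\le2^{-k}$. Then $\|p_a\|_1\le Y^{m-\rho}e^\varepsilon/(1-\varepsilon)$.

Under $\beta^m$, the vectors $a_i$ define independent uniform linear functionals on $V$. Given the earlier ones, each lies in their span with probability at most $2^{k-v}$. The number of indices $i$ for which this happens is $m-\rho$. So $\Ex Y^{m-\rho}\le(1+\varepsilon)^m$, and
\[
\Ex_{a\sim\beta^m}\|p_a\|_1\le\frac{(1+\varepsilon)^ke^\varepsilon}{1-\varepsilon}\le2.
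\]
The lemma follows from \eqref{eq:mult} and the triangle inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:vanish}]
Let $Y=2^M$ and $A=242$. There are polynomials $p$ and $\tilde p$ of degree less than $j$ such that, for $y=2^h\le Y$,
\[
|R(h)-p(y)|\le A(y/Y)^j\qquad\text{and}\qquad|R'(h)-\tilde p(y)|\le A(y/Y)^j .
\]
The polynomial $N(y)=p(y)-y^j\tilde p(y)$ has degree less than $2j$. Since $R(h)=y^jR'(h)$, at the points $y=1,2,\dots,2^{2j-1}$ we have
\[
|N(y)|\le A\,(y^j+y^{2j})\,Y^{-j}\le2A\cdot2^{4j^2}Y^{-j}.
\]
By Lemma~\ref{lem:lagrange}, $\|N\|_1\le120A\cdot2^{4j^2}Y^{-j}$. The polynomials $p$ and $y^j\tilde p$ have no monomial in common, so $\|p\|_1\le\|N\|_1$. For $1\le y\le Y$ we conclude that
\[
|R(h)|\le\|p\|_1\,y^j+A(y/Y)^j\le121A\cdot2^{4j^2}(y/Y)^j\le2^{5j^2}(y/Y)^j,
\]
where the last step uses $j\ge8$.
\end{proof}

\end{document}
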